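\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\wt}{wt}

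\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Rational points and ranks in unramified towers of curves. The number field case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every real number $M$ there is a number field over which curves of arbitrarily large genus $g$ have at least $Mg$ rational points and a Jacobian of rank at least $Mg$. Hence neither quantity has an asymptotic linear bound in $g$ with a slope independent of the field. To our knowledge, the largest slopes previously attained over any fixed number field were $8$ for points and $4$ for ranks. Our curves form an unramified $2$-tower over a hyperelliptic curve, and the number of points that split completely in the tower can exceed any given power of the genus of the base. Whether the slopes can be infinite over a single number field remains open.
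\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be a number field. By a \emph{curve} we mean a smooth projective geometrically connected curve. For $g\geq 2$, let $B(K,g)$ be the supremum of $\#C(K)$, and let $r(K,g)$ be the supremum of $\rank\Jac(C)(K)$, over all curves $C/K$ of genus $g$. Caporaso, Harris and Mazur \cite{CHM97} deduced the finiteness of $B(K,g)$ from the weak Lang conjecture, and Pacelli \cite{Pac} showed that the bound then depends only on $g$ and $[K:\BQ]$. Unconditionally, $\#C(K)$ is bounded in terms of $g$, $[K:\BQ]$ and the rank, see \cite{DGH}. The problem of how fast the number of points can grow with the genus is taken up in \cite{CHM95}. Set
\[
 A(K)\coloneqq\limsup_{g\to\infty}\frac{B(K,g)}{g},\qquad R(K)\coloneqq\limsup_{g\to\infty}\frac{r(K,g)}{g}.
\]

The known lower bounds come from families of curves with many sections. Improving on constructions of N\'eron \cite{Ner} and of Mestre (see \cite{CHM95}), Shioda \cite{Shi} obtained $B(\BQ,g)\geq 8g+16$ and $r(\BQ,g)\geq 4g+7$. Thus
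\[
 A(K)\geq 8\quad\text{and}\quad R(K)\geq 4,
\]
and we know of no better bound in the literature for any number field. The curves of Brumer and Harris with $16(g+1)$ points (see \cite{CHM95}) use roots of unity whose order grows with $g$, so they give no information on $A(K)$. A single curve acquires as many points as we please over a finite extension. The difficulty is to keep the field fixed while the genus grows.

Over a finite field $\BF_q$, the analogue of $A(K)$ is the constant $A(q)$ of Ihara \cite{Iha}. Serre \cite{Ser} proved that $A(q)$ tends to infinity with $q$, using infinite unramified towers in which many rational points split completely. Towers with a split point over more general fields were studied by Frey, Kani and V\"olklein \cite{FKV}. They are harder to construct over number fields, where the decomposition group of a point is no longer generated by one Frobenius element. Recently, Keller and Pagano \cite{KP} developed Golod--Shafarevich towers for arithmetic surfaces, and obtained infinite unramified towers of curves over $\BQ$ with a split rational point. See also the work of Chenal \cite{Che}.

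In this paper, we settle the question of whether $A(K)$ and $R(K)$ are bounded independently of $K$. Neither of them is. By a \emph{tower} over a curve $C/\BQ$ we mean an infinite sequence
\[
 \cdots\longrightarrow C_2\longrightarrow C_1\longrightarrow C_0=C
\]
of \'etale double covers of curves over $\BQ$. We write $g_i$ for the genus of $C_i$ and $J_i$ for its Jacobian, so that $g_i-1=2^i(g_0-1)$.

\begin{thm}\label{thm-main}
There is an absolute constant $\kappa$ with the following property. For every real number $M\geq 2$, there exist a totally real Galois number field $K$ with
\[
 [K:\BQ]\leq\exp\exp\bigl(\kappa(\log M)^2\bigr)
\]
and a tower $(C_i)$ with $g_0\geq 2$ such that
\[
 \#C_i(K)\geq Mg_i\quad\text{and}\quad\rank J_i(K)\geq Mg_i,\quad\text{for all $i\geq 0$}.
\]
In particular, $\sup_KA(K)=\sup_KR(K)=\infty$.
\end{thm}

The base of the tower is explicit. We say that a point of $C(K)$ \emph{splits completely} if all geometric points above it, on every $C_i$, are defined over $K$. Theorem \ref{thm-main} follows from the case $u=2$ of the next result.

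\begin{thm}\label{thm-power}
Let $u\geq 1$ be an integer. There is a constant $\kappa_u$ such that the following holds for all sufficiently large $g$. Let $C$ be the curve of genus $g$ given by
\[
 y^2=(x-1)(x-2)\cdots(x-2g-2).
\]
Then there exist a tower $(C_i)$ over $C$ and a totally real Galois number field $K$ of degree at most $\exp\exp(\kappa_u(\log g)^2)$ such that
\begin{enumerate}
 \item at least $g^u$ points of $C(K)$ split completely;
 \item $\rank J_i(K)\geq 2^ig^u$ for all $i\geq 0$.
\end{enumerate}
\end{thm}

Let us describe the construction. Let $\Sigma\subset\BZ$ be a set of even cardinality $n=2g+2\geq 6$. Set $f(x)\coloneqq\prod_{a\in\Sigma}(x-a)$, and let $C$ be the curve $y^2=f(x)$. Let $S$ be the set of primes dividing the difference of two distinct elements of $\Sigma$. For $b\in\BZ\smallsetminus\Sigma$, let $S_b$ be the union of $S$ and the set of primes dividing $f(b)$. Define
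\begin{equation}\label{eq-invariants}
 c\coloneqq\#S+1,\qquad c_b\coloneqq\#S_b+1,\qquad r_b\coloneqq\dim_{\BF_2}\langle b-a\mid a\in\Sigma\rangle,
\end{equation}
where the span is taken in $\BQ^\times/\BQ^{\times2}$.

\begin{thm}\label{thm-criterion}
Let $T=\{b_1,\ldots,b_N\}$ be a non-empty subset of $\BZ\smallsetminus\Sigma$. Suppose that $t\in(0,1)$ satisfies
\begin{equation}\label{eq-conditions}
 \eta\coloneqq(n-1)t-1-n(c+1)t^2>0\quad\text{and}\quad\theta\coloneqq\max_{b\in T}\,(r_bt+c_bt^2)<1.
\end{equation}
Set $e\coloneqq\max_{b\in T}c_b$, and let $m\geq 2$ be an integer with $2N\theta^m<\eta$. Then there exist a tower $(C_i)$ over $C$ and finite Galois extensions $K_b/\BQ$, for $b\in T$, with the following properties.
\begin{enumerate}
 \item For all $i$, every geometric point of $C_i$ above $x=b$ is defined over $K_b$.
 \item The field $K_b$ is unramified at the primes outside $S_b$, and $\log_2[K_b:\BQ]\leq me^m$.
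 \item If $b>\max\Sigma$, then $K_b$ is totally real.
 \item Assume that for each $k$ there is a prime $p_k\notin S$ which divides $f(b_k)$ exactly once and divides no $f(b_j)$ with $j<k$. Let $K$ be the compositum of the fields $K_b$. Then $\rank J_i(K)\geq 2^{i-1}N$ for all $i$.
\end{enumerate}
\end{thm}

The proof has three steps. First, the pro-$2$ group classifying covers of $\BP^1_{\Qbar}$ that are ramified only at $\Sigma$, with index at most two, has $n-1$ generators. The Galois group of $\BQ$ acts on it through a group with $c$ generators. When $c$ is small compared with $n$, the largest quotient $G$ on which this action is trivial satisfies the Golod--Shafarevich condition. This is the first inequality in \eqref{eq-conditions}.

Second, each $b\in T$ has a decomposition group $H_b\subset G$. We cannot afford the relations that would make all of these groups trivial, since we need $N$ to be much larger than $n$. We make them \emph{finite} instead. Under the second inequality in \eqref{eq-conditions}, this can be done by relations of arbitrarily small total weight, however large $N$ is. The finite groups that remain are the Galois groups of the fields $K_b$.

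Third, the fiber above $b_k$ collapses in pairs modulo $p_k$. The differences of these pairs lie in the kernel of reduction of $J_i$, where Clifford's theorem shows that at least half of them are independent.

To deduce Theorem \ref{thm-power}, we take $\Sigma=\{1,\ldots,n\}$, so that $c=o(n)$. For $b$ bounded by a fixed power of $n$, the condition on $b$ can be met as soon as a fixed positive proportion of $b-1,\ldots,b-n$ have no prime factor larger than $n$. A positive proportion of the integers $b$ in this range have that property.

\begin{remark}
The first step follows the same principle as \cite{KP}, and we claim no novelty for the existence of a tower with a split point (Proposition \ref{prop-constant}). Making subgroups with few generators finite by imposing long commutators is an idea of Golod \cite{Gol}, developed with weights by Ershov and Jaikin-Zapirain \cite{EJ}. Hajir, Maire and Ramakrishna \cite{HMR} cut towers of number fields in a related way, by powers of Frobenius elements. Separating points by their fields of definition is classical, see \cite{FJ}, and Clifford's theorem plays a similar role in Stoll's form of Chabauty's method \cite{Sto}. Our contribution is to show that Golod's argument applies to the decomposition groups of far more points than the genus, and to draw the consequences for points and ranks.
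\end{remark}

We stress that $K$ depends on $M$ in Theorem \ref{thm-main}. We do not decide whether $A(K)$ or $R(K)$ is infinite for some number field, and we do not improve the bounds over $\BQ$.

The paper is organized as follows. In \S\ref{sec-groups}, we prove the group-theoretic statement needed in the second step. In \S\ref{sec-towers}, we construct the towers and prove parts (1)--(3) of Theorem \ref{thm-criterion}. Part (4) is proved in \S\ref{sec-rank}. In \S\ref{sec-interval}, we treat consecutive branch points and deduce Theorems \ref{thm-main} and \ref{thm-power}. In \S\ref{sec-comparison}, we explain why the field should be expected to vary in this construction. Appendix \ref{app-GS} recalls the proof of the Golod--Shafarevich inequality.

\section{Finite subgroups of Golod--Shafarevich quotients}\label{sec-groups}

\subsection{Notations}\label{subsec-groupnot}
Generators and presentations of profinite groups are understood in the topological sense. For a pro-$2$ group $G$, we write $\Phi(G)$ for its Frattini subgroup. It contains all squares and commutators, and a subset generates $G$ if and only if its image generates $G/\Phi(G)$. Commutators of length $m$ are left-normed: $[h_1,\ldots,h_m]=[[h_1,\ldots,h_{m-1}],h_m]$.

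Let $\fF$ be the free pro-$2$ group on $x_1,\ldots,x_d$. We identify $\BF_2[[\fF]]$ with the ring $\CA$ of non-commutative power series in $u_1,\ldots,u_d$ by $x_i\mapsto 1+u_i$. Let $\fm$ be the maximal ideal of $\CA$. The \emph{degree} of $w\in\fF$ is
\[
 \deg w\coloneqq\sup\{k\mid w-1\in\fm^k\}\in\{1,2,\ldots,\infty\}.
\]
We have
\begin{equation}\label{eq-degrees}
 \deg[v,w]\geq\deg v+\deg w,\qquad\deg w^2\geq 2\deg w,
\end{equation}
and $\deg w\geq 2$ for $w\in\Phi(\fF)$. For $t\in(0,1)$, we put $t^\infty=0$.

\begin{thm}[\cite{GS,Vin}]\label{thm-GS}
Let $\CR$ be a finite family of elements of $\Phi(\fF)$. If
\[
 1-dt+\sum_{w\in\CR}t^{\deg w}<0
\]
for some $t\in(0,1)$, then the pro-$2$ group $\langle x_1,\ldots,x_d\mid\CR\rangle$ is infinite.
\end{thm}
\begin{proof}
See \cite[\S3]{Ers} or Appendix \ref{app-GS}.
\end{proof}

\subsection{Subgroups of small weight}

\begin{defn}
Let $G$ be a pro-$2$ group and fix $t\in(0,1)$. The \emph{weight} of $h\in G$ is
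\[
 \wt(h)\coloneqq\begin{cases}t^2&\text{if $h\in\Phi(G)$},\\ t&\text{otherwise}.\end{cases}
\]
The weight of a finite family of elements is the sum of the weights of its members.
\end{defn}

\begin{lemma}\label{lem-nilpotent}
Let $e,m\geq 2$ be integers. Let $\Lambda$ be an abstract group generated by at most $e$ elements. Suppose that the $2^m$-th power of each generator, and each commutator of length $m$ in the generators, is trivial. Then $\Lambda$ is finite and $\log_2\#\Lambda\leq me^m$.
\end{lemma}
\begin{proof}
The $j$-th term $\gamma_j\Lambda$ of the lower central series is the normal closure of the commutators of length $j$ in the generators. Hence $\gamma_m\Lambda=1$. The group $\gamma_j\Lambda/\gamma_{j+1}\Lambda$ is a quotient of the $j$-th tensor power of $\Lambda^{\mathrm{ab}}$, and $\Lambda^{\mathrm{ab}}$ is a quotient of $(\BZ/2^m)^e$. Therefore
\[
 \log_2\#\Lambda\leq m(e+e^2+\cdots+e^{m-1})\leq me^m.\qedhere
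\]
\end{proof}

The following is a quantitative form of the argument of \cite{Gol}.

\begin{prop}\label{prop-golod}
Let $G$ be the quotient of $\fF$ by at most $r$ relations lying in $\Phi(\fF)$. Let $t\in(0,1)$ be such that $\eta\coloneqq dt-1-rt^2>0$. Let $H_1,\ldots,H_N$ be closed subgroups of $G$, each generated by a family of at most $e$ elements and of weight at most $\theta$, where $e\geq 2$ and $\theta<1$. Let $m\geq 2$ satisfy $2N\theta^m<\eta$.

Then there is a closed normal subgroup $\CN$ of $G$, contained in $\Phi(G)$, such that $G/\CN$ is infinite and the image of each $H_k$ in $G/\CN$ has order at most $2^{me^m}$.
\end{prop}
\begin{proof}
Fix $k$, and let $h_1,\ldots,h_s$ be the given generators of $H_k$. Since $\Phi(\fF)$ maps onto $\Phi(G)$, we can lift $h_j$ to an element $w_j\in\fF$ with $t^{\deg w_j}\leq\wt(h_j)$. Let $\CR_k$ be the family consisting of the elements
\[
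 [w_{j_1},\ldots,w_{j_m}]\quad(1\leq j_1,\ldots,j_m\leq s),\qquad w_j^{2^m}\quad(1\leq j\leq s).
\]
They lie in $\Phi(\fF)$. By \eqref{eq-degrees}, we have
\[
 \sum_{w\in\CR_k}t^{\deg w}\leq\Bigl(\sum_j\wt(h_j)\Bigr)^m+\sum_j\wt(h_j)^{2^m}\leq 2\theta^m.
\]
Let $\CN$ be the closed normal subgroup of $G$ generated by the images of $\CR_1,\ldots,\CR_N$. For the resulting presentation of $G/\CN$, the expression in Theorem \ref{thm-GS} is at most
\[
 1-dt+rt^2+2N\theta^m=2N\theta^m-\eta<0.
\]
So $G/\CN$ is infinite. By Lemma \ref{lem-nilpotent}, the abstract subgroup of $G/\CN$ generated by the images of $h_1,\ldots,h_s$ has order at most $2^{me^m}$. Being finite, it is closed, and so it is the whole image of $H_k$.
\end{proof}

\section{Construction of the towers}\label{sec-towers}

\subsection{Notations}\label{subsec-covers}
We keep $\Sigma$, $n$, $f$, $C$, $S$, $S_b$ and the numbers \eqref{eq-invariants} from the Introduction. As $n\geq 6$, the set $S$ contains $2$, $3$ and $5$. We put $S_\infty\coloneqq S$ and $\Gamma\coloneqq\Gal(\Qbar/\BQ)$.

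Let $\Omega$ be the maximal pro-$2$ extension of $\Qbar(x)$ which is unramified outside $\Sigma$ and whose inertia groups at $\Sigma$ have order at most two. It is Galois over $\BQ(x)$. Setting $\Delta\coloneqq\Gal(\Omega/\Qbar(x))$ and $\Pi\coloneqq\Gal(\Omega/\BQ(x))$, we have an exact sequence
\[
 1\longrightarrow\Delta\longrightarrow\Pi\longrightarrow\Gamma\longrightarrow 1.
\]
By the Riemann existence theorem, $\Delta$ has the pro-$2$ presentation
\begin{equation}\label{eq-Delta}
 \Delta=\bigl\langle x_1,\ldots,x_{n-1}\bigm|x_1^2,\ldots,x_{n-1}^2,\ (x_1\cdots x_{n-1})^2\bigr\rangle.
\end{equation}

For each $b\in(\BZ\smallsetminus\Sigma)\cup\{\infty\}$, we choose a place of $\Omega$ above $b$. It is unramified over $\BQ(x)$ and has residue field $\Qbar$. Its decomposition group therefore maps isomorphically to $\Gamma$, and defines a continuous section $s_b:\Gamma\to\Pi$.

Set
\[
 E_0\coloneqq\BQ(x)\Bigl(\sqrt{(x-a)/(x-a')}\Bigm|a,a'\in\Sigma\Bigr).
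\]
This field is regular over $\BQ$ and has degree $2^{n-1}$ over $\BQ(x)$, and $\Qbar E_0$ is the fixed field of $\Phi(\Delta)$. It contains $\BQ(C)$ because $n$ is even. All the functions $(x-a)/(x-a')$ take the value $1$ at $\infty$, so $\infty$ splits completely in $E_0$. Hence $s_\infty(\Gamma)$ fixes $E_0$, and it acts trivially on $\Delta/\Phi(\Delta)$ by conjugation.

\subsection{Ramification of the Galois action}\label{subsec-ram}

\begin{lemma}\label{lem-generators}
Let $S'$ be a finite set of primes. A pro-$2$ quotient $H$ of $\Gamma$ which is unramified at the primes outside $S'$ can be generated by $\#S'+1$ elements.
\end{lemma}
\begin{proof}
The group $H/\Phi(H)$ is the Galois group of a subfield of $\BQ(\sqrt{-1},\sqrt{p}\mid p\in S')$.
\end{proof}

Let $p\notin S$ be a prime. Choose a place of $\Qbar$ above $p$, and let $I\subset\Gamma$ be its inertia group. Set $F\coloneqq\Qbar^{I}$, and let $\CO\subset F$ be the valuation ring, which is a strict henselization of $\BZ_{(p)}$. The elements of $\Sigma$ define disjoint sections of $\BP^1_{\CO}$. Let $U$ be their complement.

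We use Grothendieck's specialization theorem \cite[Exp.~XIII, Corollaire 2.9]{SGA1} in the following form: if $Q$ is a finite group of order prime to $p$, then every $Q$-torsor over $U_{\Qbar}$ is the base change of a $Q$-torsor over $U$.

\begin{lemma}\label{lem-inertia}
Let $p\notin S$, and keep the above notations.
\begin{enumerate}
 \item The group $s_\infty(I)$ commutes with $\Delta$.
 \item If $p\notin S_b$, then $s_b$ and $s_\infty$ agree on $I$.
 \item Let $E_1\subset\Omega$ be a finite Galois extension of $\BQ(x)$ fixed by $s_\infty(\Gamma)$. Then $FE_1$ is the function field of a finite \'etale Galois cover of $U$ of $2$-power degree.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Omega'$ be the fixed field of an open characteristic subgroup of $\Delta$. It is Galois over $\BQ(x)$. Since $\Delta$ is finitely generated, these fields exhaust $\Omega$. Set $Q\coloneqq\Gal(\Omega'/\Qbar(x))$.

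The $Q$-torsor over $U_{\Qbar}$ with function field $\Omega'$ comes from a $Q$-torsor $V\to U$. Let $F(V)\subset\Omega'$ be the function field of $V$. Then $\Omega'=F(V)\otimes_F\Qbar$, and so
\[
 \Gal(\Omega'/F(x))=Q\times\Gal(\Omega'/F(V)),
\]
where the second factor maps isomorphically to $I$.

Suppose that $p\notin S_b$, where $b=\infty$ is allowed. Then $b$ is an $\CO$-point of $U$. The fiber of $V$ above it is a trivial torsor, because $\CO$ is strictly henselian. Thus $b$ splits completely in $F(V)/F(x)$. It follows that for $\sigma\in I$, the restriction of $s_b(\sigma)$ to $\Omega'$ is the unique element of the second factor lifting $\sigma$. This element commutes with $Q$ and does not depend on $b$, which proves (1) and (2).

For (3), take $\Omega'\supset E_1$. We have just seen that $F(V)$ is the fixed field of $s_\infty(I)$ in $\Omega'$. So $FE_1\subset F(V)$, and $FE_1$ is the function field of the quotient of $V$ by a normal subgroup of $Q$.
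\end{proof}

\subsection{A regular Galois extension of $\BQ(x)$}

\begin{prop}\label{prop-constant}
There is a field $E$ with $E_0\subset E\subset\Omega$ which has the following properties.
\begin{enumerate}
 \item It is regular over $\BQ$, Galois over $\BQ(x)$, and fixed by $s_\infty(\Gamma)$.
 \item The group $G\coloneqq\Gal(E/\BQ(x))$ is the quotient of a free pro-$2$ group of rank $n-1$ by at most $n(c+1)$ relations lying in its Frattini subgroup. The fixed field of $\Phi(G)$ is $E_0$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\alpha:\Gamma\to\Aut(\Delta)$ be the action by conjugation through $s_\infty$. Its image lies in the kernel of $\Aut(\Delta)\to\Aut(\Delta/\Phi(\Delta))$, which is a pro-$2$ group by \cite[Proposition 5.5]{DDMS}. By Lemma \ref{lem-inertia} (1), $\alpha$ is unramified outside $S$. By Lemma \ref{lem-generators}, the group $\alpha(\Gamma)$ is generated by $c$ elements $\alpha_1,\ldots,\alpha_c$.

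Let $\Delta'$ be the closed normal subgroup of $\Delta$ generated by the elements
\[
 x_i^{-1}\alpha_j(x_i)\in\Phi(\Delta),\qquad 1\leq i\leq n-1,\quad 1\leq j\leq c.
\]
Set $G\coloneqq\Delta/\Delta'$, with quotient map $q:\Delta\to G$. By \eqref{eq-Delta}, the group $G$ has a presentation of the required kind with $n+c(n-1)\leq n(c+1)$ relations.

The automorphisms $\beta$ of $\Delta$ with $q\circ\beta=q$ form a closed subgroup of $\Aut(\Delta)$. It contains each $\alpha_j$, and hence all of $\alpha(\Gamma)$. Consequently,
\[
 \psi:\Pi\longrightarrow G,\qquad h\,s_\infty(\sigma)\longmapsto q(h)\quad(h\in\Delta,\ \sigma\in\Gamma)
\]
is a continuous surjective homomorphism. Let $E$ be the fixed field of $\ker\psi=\Delta's_\infty(\Gamma)$. It is regular over $\BQ$ because $\psi(\Delta)=G$. It contains $E_0$ because $\Delta'\subset\Phi(\Delta)$ and $s_\infty(\Gamma)$ both fix $E_0$. Finally, $G/\Phi(G)$ has order $2^{n-1}$ and surjects onto $\Gal(E_0/\BQ(x))$, so these two groups are equal.
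\end{proof}

\subsection{Decomposition groups}
For $b\in\BZ\smallsetminus\Sigma$, set
\[
 z_b\coloneqq\psi\circ s_b:\Gamma\longrightarrow G,\qquad H_b\coloneqq z_b(\Gamma).
\]
Then $H_b$ is the decomposition group of a place of $E$ above $b$.

\begin{lemma}\label{lem-weight}
The homomorphism $z_b$ is unramified outside $S_b$. For $t\in(0,1)$, the group $H_b$ is generated by a family of $c_b$ elements of $G$ of weight at most $r_bt+c_bt^2$.
\end{lemma}
\begin{proof}
The first assertion follows from Lemma \ref{lem-inertia} (2), since $\psi\circ s_\infty$ is trivial. By Lemma \ref{lem-generators}, the group $H_b$ has generators $h_1,\ldots,h_{c_b}$.

The image of $H_b$ in $G/\Phi(G)=\Gal(E_0/\BQ(x))$ is the decomposition group of $b$ in $E_0$. It is isomorphic to the Galois group of
\[
 \BQ\Bigl(\sqrt{(b-a)/(b-a')}\Bigm|a,a'\in\Sigma\Bigr)
\]
over $\BQ$, so its dimension $s$ over $\BF_2$ is at most $r_b$. After reordering, the images of $h_1,\ldots,h_s$ form a basis of it. For $j>s$, we multiply $h_j$ by a suitable word in $h_1,\ldots,h_s$ so that it lies in $\Phi(G)$. The new family still generates $H_b$, and its weight is $st+(c_b-s)t^2$.
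\end{proof}

\subsection{The towers}\label{subsec-towers}

\begin{proof}[Proof of Theorem \ref{thm-criterion} (1)--(3)]
By Proposition \ref{prop-constant} and Lemma \ref{lem-weight}, we can apply Proposition \ref{prop-golod} to $G$ and the subgroups $H_b$, for $b\in T$. We obtain an infinite quotient $\ol G=G/\CN$ with $\CN\subset\Phi(G)$. Let $\ol E\subset E$ be the fixed field of $\CN$. Then
\begin{equation}\label{eq-fields}
 \BQ(C)\subset E_0\subset\ol E.
\end{equation}

Set $G_0\coloneqq\Gal(\ol E/\BQ(C))$. Since $\ol G$ is an infinite pro-$2$ group, there is a chain $G_0\supset G_1\supset\cdots$ of open normal subgroups of $\ol G$ with $[G_i:G_{i+1}]=2$. The fixed field of $G_i$ is regular over $\BQ$, so it is the function field of a curve $C_i$, and $C_i\to\BP^1$ is Galois of degree $2^{i+1}$. This map is ramified only above $\Sigma$, with indices at most two. The map $C\to\BP^1$ already has index two above every point of $\Sigma$. Hence $C_i\to C$ is \'etale, and $(C_i)$ is a tower.

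For $b\in T$, let $K_b$ be the fixed field of the kernel of the composite of $z_b$ with $G\to\ol G$. Its Galois group is the image of $H_b$ in $\ol G$. So (2) follows from Proposition \ref{prop-golod} and Lemma \ref{lem-weight}. The field $K_b$ is the residue field of every place of $\ol E$ above $b$, which gives (1).

Suppose that $b>\max\Sigma$. Choose a finite Galois subextension of $\ol E/\BQ(x)$ whose places above $b$ have residue field $K_b$, and let $Y$ be its curve. The map $Y(\BC)\to\BP^1(\BC)$ is a covering above the arc $[b,\infty]\subset\BP^1(\BR)$. All points of $Y$ above $\infty$ are rational, since $s_\infty(\Gamma)$ fixes $E$. By the uniqueness of path lifting, each lift of the arc coincides with its complex conjugate. Thus all points of $Y(\BC)$ above $b$ are real, and (3) follows.
\end{proof}

\begin{example}
Take $\Sigma=\{1,\ldots,1000\}$ and $T=\{1001,\ldots,5000\}$, so that $g=499$. There are $168$ primes below $1000$ and $669$ primes below $5000$. Hence $c=169$, and $r_b,c_b\leq 670$ for $b\in T$. With $t=1/750$, we find
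\[
 \eta=\frac{999}{750}-1-\frac{170000}{750^2}>0.029,\qquad\theta\leq 670\,(t+t^2)<0.9.
\]
So $8000$ points of $C$ split completely over some number field $K$, and $A(K)\geq 8000/498>16$.
\end{example}

\section{Mordell--Weil ranks in the towers}\label{sec-rank}
In this section, we prove Theorem \ref{thm-criterion} (4). We fix a curve $C_i$ in the tower of \S\ref{subsec-towers}.

\subsection{The points of one fiber}

\begin{prop}\label{prop-onefiber}
Let $b\in\BZ\smallsetminus\Sigma$, and let $p\notin S$ be a prime dividing $f(b)$ exactly once. Then there exist a subgroup $\Lambda\subset J_i(\Qbar)$, generated by differences of points above $b$, and an element $\tau$ of an inertia group at $p$, such that $\rank\Lambda\geq 2^{i-1}$ and $\tau$ acts on $\Lambda$ by $-1$.
\end{prop}
\begin{proof}
We use $I$, $F$, $\CO$ and $U$ from \S\ref{subsec-ram}, and write $k$ for the residue field of $\CO$. There is a unique $a\in\Sigma$ with $p\mid b-a$, and $b-a$ is a uniformizer of $\CO$. Set
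\[
 \varpi\coloneqq\sqrt{b-a},\qquad\CO'\coloneqq\CO[\varpi].
\]
Then $\CO'$ is a discrete valuation ring of absolute ramification index two, and $\CO'/\varpi^2$ is the ring of dual numbers over $k$. Choose $\tau\in I$ with $\tau(\varpi)=-\varpi$.

We first describe the points above $b$. Let $\CY$ be the normalization of $\BP^1_\CO$ in the function field of $C_{i,F}$. By Lemma \ref{lem-inertia} (3), it is \'etale and Galois over $U$, of degree prime to $p$. By Abhyankar's lemma \cite[Exp.~XIII, \S5]{SGA1}, its strict henselization at a closed point above $a'\in\Sigma$ is obtained from that of $\BP^1_\CO$ by adjoining a root of $x-a'$. This is a square root, as the ramification index on the generic fiber is two. In particular, $\CY$ is smooth and proper over $\CO$, and its special fiber $\CY_k$ is a curve of genus $g_i$.

There are $2^i$ points $w_1,\ldots,w_{2^i}$ of $\CY_k$ above $a$. At $w_j$ we have an \'etale local coordinate $z$ with $z^2=x-a$. Let $W_j\in\CY(\CO)$ be the section $z=0$, and let $P_j^{\pm}\in\CY(\CO')$ be the points $z=\pm\varpi$. The points $P_j^\pm$ lie above $b$, and $\tau$ exchanges $P_j^+$ and $P_j^-$. Let $\Lambda$ be the group generated by the classes
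\[
 D_j\coloneqq[P_j^+-P_j^-],\qquad 1\leq j\leq 2^i.
\]
Then $\tau$ acts on $\Lambda$ by $-1$.

It remains to bound the rank. Let $\CJ\coloneqq\Pic^0_{\CY/\CO}$, which is an abelian scheme. The group $\Lambda$ is contained in
\[
 \CJ^1\coloneqq\ker\bigl(\CJ(\CO')\to\CJ(k)\bigr).
\]
Since $p\geq 7$, the ramification index of $\CO'$ is less than $p-1$. Hence $\CJ^1$ is torsion-free, see \cite[Appendix]{Kat}. Reduction modulo $\varpi^2$ gives a homomorphism
\[
 \lambda:\CJ^1\longrightarrow\Lie\CJ_k=H^0(\CY_k,\Omega^1)^\vee.
\]
Modulo $\varpi^2$, the point $P_j^\pm$ is the tangent vector $\pm\partial/\partial z$ at $w_j$. The differential at $w_j$ of the map $P\mapsto[P-W_j]$ is dual to the evaluation of differentials at $w_j$, see \cite[\S2]{Mil}. Therefore $\lambda(D_j)$ is, up to sign, the functional
\[
 \omega\longmapsto 2\,(\omega/dz)(w_j).
\]

Set $W\coloneqq\sum_jw_j$. By the Riemann--Roch theorem, the $k$-span of these functionals has dimension
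\[
 g_i-h^0(\Omega^1(-W))=\deg W+1-h^0(W).
\]
We have $\deg W=2^i\leq g_i-1$, so the effective divisor $W$ is special. Clifford's theorem gives $h^0(W)\leq\frac12\deg W+1$. So the dimension is at least $2^{i-1}$.

Choose a set of at least $2^{i-1}$ indices $j$ for which the $\lambda(D_j)$ are linearly independent over $k$. Suppose that there is a non-trivial relation $\sum n_jD_j=0$ among the corresponding classes. As $\CJ^1$ is torsion-free, we may assume that some $n_j$ is prime to $p$. Applying $\lambda$, we get a contradiction.
\end{proof}

\subsection{Independence of different fibers}

\begin{proof}[Proof of Theorem \ref{thm-criterion} (4)]
Let $\Lambda_k$ and $\tau_k$ be given by Proposition \ref{prop-onefiber} for the pair $(b_k,p_k)$. By part (1) of the theorem, we have $\Lambda_k\subset J_i(K_{b_k})\subset J_i(K)$. If $j<k$, then $p_k\notin S_{b_j}$. By part (2), the element $\tau_k$ then fixes $K_{b_j}$, and hence acts trivially on $\Lambda_j$.

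Suppose that $y_1+\cdots+y_k=0$ in $J_i(K)\otimes\BQ$, with $y_j\in\Lambda_j\otimes\BQ$. Applying $1-\tau_k$ gives $2y_k=0$. By descending induction, the sum of the spaces $\Lambda_k\otimes\BQ$ is direct. Thus $\rank J_i(K)\geq 2^{i-1}N$.
\end{proof}

\section{The case $\Sigma=\{1,\ldots,n\}$}\label{sec-interval}
In this section, we take $\Sigma=\{1,\ldots,n\}$ and look for a large set $T$ to which Theorem \ref{thm-criterion} applies. Fix an integer $v\geq 2$, and set
\[
 L\coloneqq n^v,\qquad X\coloneqq L^6.
\]
All asymptotic notation refers to $n\to\infty$, and all implied constants may depend on $v$. We write $\pi(n)$ for the number of primes up to $n$.

\subsection{Intervals with many smooth numbers}
A positive integer is \emph{$n$-smooth} if it has no prime factor larger than $n$. By Dickman's theorem \cite[Chapter III.5]{Ten}, the number $\Psi$ of $n$-smooth integers up to $X=n^{6v}$ satisfies
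\[
 \Psi=(\varrho(6v)+o(1))X,
\]
where $0<\varrho(6v)<1$ depends only on $v$. Set $\delta\coloneqq\varrho(6v)/4$.

\begin{defn}
An integer $b$ with $n<b\leq X$ is \emph{admissible} if at least $\delta n$ of the numbers $b-1,\ldots,b-n$ are $n$-smooth.
\end{defn}

\begin{lemma}\label{lem-admissible}
For $n$ sufficiently large, there are at least $2\delta X$ admissible integers.
\end{lemma}
\begin{proof}
For $n<b\leq X$, let $\nu(b)$ be the number of $n$-smooth integers among $b-1,\ldots,b-n$. Each $n$-smooth integer in $[n,X-n]$ is counted for $n$ values of $b$. If $N_0$ denotes the number of admissible integers, then
\[
 n(\Psi-2n)\leq\sum_{n<b\leq X}\nu(b)\leq nN_0+\delta nX.
\]
Hence $N_0\geq(3\delta-o(1))X$.
\end{proof}

\begin{lemma}\label{lem-numerics}
Set $t\coloneqq(1+\delta)/n$. For $n$ sufficiently large and every admissible $b$, we have
\[
 (n-1)t-1-n(c+1)t^2\geq\frac{\delta}{2},\qquad c_b\leq 7vn,\qquad r_bt+c_bt^2\leq 1-\frac{\delta^2}{2}.
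\]
\end{lemma}
\begin{proof}
We have $c\leq\pi(n)+1=o(n)$. So the first expression equals $\delta-o(1)$.

Each $b-a$ is a positive integer less than $n^{6v}$, and so has fewer than $6v$ prime factors larger than $n$. Hence $c_b\leq\pi(n)+1+6vn$, which gives the second inequality.

The $n$-smooth integers span a subspace of $\BQ^\times/\BQ^{\times2}$ of dimension $\pi(n)$. At most $(1-\delta)n$ of the numbers $b-a$ are not $n$-smooth. Thus $r_b\leq\pi(n)+(1-\delta)n$, and
\[
 r_bt+c_bt^2\leq(1-\delta)(1+\delta)+o(1),
\]
uniformly in $b$.
\end{proof}

\subsection{New prime divisors}
Let $\CP$ be the set of primes in $(L,2L]$. It is disjoint from $S$, and $\#\CP\gg L/\log n$ by Chebyshev's estimate.

\begin{lemma}\label{lem-variance}
The following holds for $n$ sufficiently large. If $\CP'\subset\CP$ satisfies $\#\CP'\geq\frac12\#\CP$, then there exist an admissible $b$ and a prime $p\in\CP'$ dividing $f(b)$ exactly once.
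\end{lemma}
\begin{proof}
Let $p\in\CP'$. Since $p>n$, the integers $b$ such that $p$ divides $f(b)$ exactly once form $n(p-1)$ residue classes modulo $p^2$. Let $\chi_p$ be the indicator function of this set. Its mean value is
\[
 q_p\coloneqq\frac{n(p-1)}{p^2}\geq\frac{n}{4L}.
\]
Set $Z\coloneqq\sum_{p\in\CP'}\chi_p$ and $\mu\coloneqq\sum_{p\in\CP'}q_p$. Then $\mu\gg n/\log n$, uniformly in $\CP'$.

For $p,p'\in\CP'$, the function $(\chi_p-q_p)(\chi_{p'}-q_{p'})$ is bounded by $1$ in absolute value and has a period at most $16L^4$. Its mean value is $0$ if $p\neq p'$, by the Chinese remainder theorem, and lies between $0$ and $q_p$ if $p=p'$. There are at most $L^2$ pairs $(p,p')$. Therefore
\[
 \sum_{b=1}^{X}(Z(b)-\mu)^2\leq\mu X+16L^6=(\mu+16)X.
\]
It follows that $Z(b)=0$ for at most $(\mu+16)\mu^{-2}X=o(X)$ integers $b\in[1,X]$. By Lemma \ref{lem-admissible}, some admissible $b$ has $Z(b)>0$.
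\end{proof}

\begin{prop}\label{prop-T}
Let $n$ be sufficiently large, and set $N\coloneqq\lceil\#\CP/(10n)\rceil$. There exist distinct admissible integers $b_1,\ldots,b_N$ and primes $p_1,\ldots,p_N\in\CP$ such that $p_k$ divides $f(b_k)$ exactly once and divides no $f(b_j)$ with $j<k$.
\end{prop}
\begin{proof}
Suppose that $b_1,\ldots,b_{k-1}$ have been chosen, where $k\leq N$. A positive integer less than $L^6$ has at most five prime factors in $\CP$. So the number of primes of $\CP$ dividing $f(b_1)\cdots f(b_{k-1})$ is at most $5n(k-1)<\frac12\#\CP$. We obtain $b_k$ and $p_k$ by applying Lemma \ref{lem-variance} to the remaining primes. The divisibility conditions force $b_k\neq b_j$ for $j<k$.
\end{proof}

\subsection{Global results}

\begin{proof}[Proof of Theorem \ref{thm-power}]
Take $n=2g+2$ and $v=u+2$. Let $T=\{b_1,\ldots,b_N\}$ be as in Proposition \ref{prop-T}. Then $N\leq n^v$ and $N\gg n^{u+1}/\log n$. In particular, $N\geq 2g^u$ for $g$ sufficiently large.

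By Lemma \ref{lem-numerics}, the hypotheses of Theorem \ref{thm-criterion} hold with
\[
 \eta\geq\delta/2,\qquad\theta\leq 1-\delta^2/2,\qquad e\leq 7vn.
\]
We can therefore take $m=O(\log n)$. Let $(C_i)$ be the resulting tower, and let $K$ be the compositum of the fields $K_b$. It is Galois over $\BQ$. It is totally real by Theorem \ref{thm-criterion} (3), since every $b\in T$ is larger than $n$. By part (2) of that theorem,
\[
 \log_2[K:\BQ]\leq Nm(7vn)^m=\exp\bigl(O((\log n)^2)\bigr).
\]
By part (1), the $2N$ points of $C$ above $T$ are defined over $K$ and split completely. By part (4), we have $\rank J_i(K)\geq 2^{i-1}N\geq 2^ig^u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $g_*\geq 2$ be an integer such that Theorem \ref{thm-power} holds for $u=2$ and all $g\geq g_*$. Apply it with $g\coloneqq\max\{g_*,\lceil M\rceil\}$. As $M\geq 2$, the ratio $\log g/\log M$ is bounded by an absolute constant. This gives the bound on $[K:\BQ]$. Both $\#C_i(K)$ and $\rank J_i(K)$ are at least $2^ig^2$. Since $g_i=1+2^i(g-1)\leq 2^ig$, both are at least $Mg_i$.
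\end{proof}

\section{Comparison with the uniformity conjecture}\label{sec-comparison}
The uniformity conjecture of \cite{CHM97} asserts that $B(K,g)$ is finite. In genus two, it limits what our construction can give over a fixed field.

\begin{prop}\label{prop-limit}
In the construction of \S\ref{subsec-towers}, let $K$ be a number field containing $K_b$ for all $b\in T$. Then $B(K,2)\geq 2\,\#T$.
\end{prop}
\begin{proof}
Choose six distinct elements $a_1,\ldots,a_6$ of $\Sigma$, and let $C'$ be the curve of genus two given by $y^2=(x-a_1)\cdots(x-a_6)$. Its function field is contained in $E_0$, and hence in $\ol E$ by \eqref{eq-fields}. So for $b\in T$, both points of $C'$ above $b$ are defined over $K_b$.
\end{proof}

\begin{remark}
The lower bounds furnished by Theorem \ref{thm-criterion} are
\[
 A(K)\geq\frac{2\,\#T}{g-1}\quad\text{and, under the hypothesis of part (4),}\quad R(K)\geq\frac{\#T}{2(g-1)}.
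\]
By Proposition \ref{prop-limit}, they cannot become arbitrarily large for one field $K$ unless $B(K,2)$ is infinite. If the uniformity conjecture is true, a proof that $A(K)$ or $R(K)$ is infinite would thus require a different construction.
\end{remark}

\appendix

\section{The Golod--Shafarevich inequality}\label{app-GS}
For the reader's convenience, we recall the classical proof of Theorem \ref{thm-GS}. We use the notations of \S\ref{subsec-groupnot}, and we discard the trivial elements of $\CR$.

\begin{proof}[Proof of Theorem \ref{thm-GS}]
Suppose that $G=\langle x_1,\ldots,x_d\mid\CR\rangle$ is finite. We have $\BF_2[G]=\CA/\fa$, where $\fa$ is the closed two-sided ideal generated by the elements $w-1$ for $w\in\CR$. Set
\[
 a_k\coloneqq\dim_{\BF_2}\CA/(\fa+\fm^{k+1})\quad\text{for $k\geq 0$},
\]
and $a_k\coloneqq 0$ for $k<0$.

As a left $\CA$-module, $\fm$ is free on $u_1,\ldots,u_d$. Hence
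\[
 \fm/(\fa\fm+\fm^{k+1})\simeq\bigl(\CA/(\fa+\fm^k)\bigr)^d
\]
has dimension $da_{k-1}$. The module $\fm/(\fa+\fm^{k+1})$ is its quotient by the left submodules generated by the elements $w-1$. The submodule generated by $w-1$ is zero if $\deg w>k$, and otherwise it is killed by $\fa+\fm^{k+1-\deg w}$. In both cases its dimension is at most $a_{k-\deg w}$. We obtain
\[
 a_k-1\geq da_{k-1}-\sum_{w\in\CR}a_{k-\deg w},\quad\text{for all $k\geq 0$}.
\]
The numbers $a_k$ are bounded by $\#G$, so $\sum_ka_kt^k$ converges for $t\in(0,1)$. Multiplying the last inequality by $t^k$ and summing over $k$, we get
\[
 \Bigl(\sum_{k\geq 0}a_kt^k\Bigr)\Bigl(1-dt+\sum_{w\in\CR}t^{\deg w}\Bigr)\geq\frac{1}{1-t}>0.
\]
This contradicts the hypothesis.
\end{proof}

\end{document}
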